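\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,parskip,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\mL}{\mathbb{L}}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mD}{\mathbb{D}}
\newcommand{\vp}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}

\title{Asymptotic stability of solitary waves in the Whitham equation\\ up to the first critical point of the momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}

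\begin{document}
\maketitle

\begin{abstract}
We prove the nonlinear asymptotic stability of solitary waves of finite amplitude in the Whitham equation. The result covers the branch that bifurcates from the Korteweg--de Vries soliton, all the way to the first critical point of the momentum, with at most finitely many exceptional speeds. It also covers trains of such waves ordered by speed. Perturbations are only assumed to be small in $L^2$, so they may be unbounded and may form shocks. We construct global dissipative solutions for all $L^2$ data. We then show that every such solution starting near a wave, or near a train, stays near it and converges to a wave, or a train, in a supercritical region $x>\beta t$. The proof combines a decay estimate for the linearized flow, a virial identity that excludes embedded eigenvalues, and a compensated compactness bound that replaces the smoothing effect of KdV-type equations.
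\end{abstract}

\section{Introduction}

This paper studies the long-time behavior of solutions near the solitary waves of the Whitham equation (WE)
\begin{equation}\label{eq:WE}
u_t+\partial_x\left(\M u+u^2\right)=0,\qquad \widehat{\M u}(\xi)=m(\xi)\hat u(\xi),\qquad m(\xi)=\sqrt{\frac{\tanh\xi}{\xi}} .
\end{equation}
The model couples the exact linear dispersion of gravity water waves to the nonlinearity of the Korteweg--de Vries (KdV) equation. Its smooth solutions can break \cite{Hur,SautWang}, and its traveling waves can peak \cite{EW}. A solitary wave $u=\vp(x-ct)$ solves
\begin{equation}\label{eq:profile}
\M\vp-c\vp+\vp^2=0 .
\end{equation}
Such waves exist from the KdV limit $c\to1$ up to a cusped wave of height $c/2$, see \cite{TWW,ENW}.

Cadiot \cite{Cadiot} gave a computer-assisted construction of a large part of this family and proved that the wave of speed $c=1.1$ is spectrally stable. He also pointed out the obstacle to a nonlinear result, namely the absence of a Cauchy theory in the energy space. For the WE the obstacle is serious. Data that are small in $L^2$ can form shocks, the Hamiltonian is not conserved across shocks, and the dispersion is too weak to smooth them.

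Our main result, Theorem \ref{th:main}, is the following. Let $\vp_c$ be the branch issuing from the KdV limit, and let $c_*$ be the first critical point of its momentum $P(c)=\|\vp_c\|_{L^2}^2$. The Vakhitov--Kolokolov condition $P'(c)>0$ ceases to hold at this speed. There is a finite set $\mathcal X$ such that, for $c\in(1,c_*)\setminus\mathcal X$ and $1<\beta<c$, every dissipative solution with $\|u(0)-\vp_c\|_{L^2}$ small satisfies
\[
\sup_{t\ge0}\|u(t)-\vp_c(\cdot-y(t))\|_{L^2}\le C\|u(0)-\vp_c\|_{L^2},\qquad
\lim_{t\to\infty}\|u(t)-\vp_{c^+}(\cdot-y(t))\|_{L^2(x>\beta t)}=0
\]
for some path $y$ and some speed $c^+$ near $c$. The same holds for ordered sums of any number of these waves. Dissipative solutions exist globally for all $L^2$ data (Proposition \ref{prop:exist}), so nothing is assumed about the existence, regularity or boundedness of the solution.

The published stability results for \eqref{eq:WE} fall into two groups. The first is variational. Ehrnstr\"om, Groves and Wahl\'en \cite{EGW} proved that a set of small solitary waves is energetically stable for as long as the solution exists and stays bounded in a higher Sobolev norm. The second is spectral. Stefanov and Wright \cite{SW} proved the spectral stability of small waves, and \cite{Cadiot} reached a wave of finite amplitude. Neither group gives convergence or describes the solution after it breaks. Global entropy solutions of related equations with less singular kernels were constructed in \cite{BN,MX}.

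Our argument draws on the theory of KdV solitons. The exponentially weighted spaces, and the use of analyticity to show that embedded eigenvalues are exceptional, are due to Pego and Weinstein \cite{PW}. Pego and Sun \cite{PS} used these spaces for the linear stability of small water waves. Monotonicity formulas and virial identities for a dual variable come from Martel and Merle \cite{MM,Martel}, and their use for trains from \cite{MMT}. Stability of KdV solitons in $L^2$ was proved in \cite{MV,MT}. The pairing of two localized estimates at different scales follows \cite{KMM}.

These methods rely on a smoothing effect and on a pointwise bound for the perturbation, and we have neither. We replace them as follows. High frequencies are carried by the Burgers part of the equation. Because the wave is lower than $c/2$, they cross it and are left behind, and a suitably weighted $L^2$ norm records this even in the presence of shocks. Low frequencies are governed by the linearized flow, which we use in a Sobolev space of negative order. The cubic terms are controlled by the interaction identity that Golse and Perthame used for conservation laws \cite{Golse,GP}. The Hamiltonian is never used. On the linear side, a virial identity valid at every amplitude reduces the absence of embedded eigenvalues to one scalar inequality for the profile (Proposition \ref{prop:criterion}).

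We do not prove that $\mathcal X$ is empty, and we do not compute $c_*$. Section \ref{sec:formulation} sets up the problem and the branch. Section \ref{sec:spectral} treats the linearized equation. Section \ref{sec:bounds} contains the nonlinear bounds and the main theorems. The existence of dissipative solutions is proved in the Appendix.

\section{Formulation of the problem}\label{sec:formulation}

We write $\|\cdot\|$ and $\ip\cdot\cdot$ for the norm and inner product of $L^2(\R)$, and $\hat u(\xi)=\int e^{-ix\xi}u\,dx$. By \cite{EW}, $\M u=K*u$, and there is a probability measure $\nu$ on $[\pi/2,\infty)$ such that
\begin{equation}\label{eq:kernel}
m(\xi)=\int\frac{s^2}{s^2+\xi^2}\,d\nu(s),\qquad K(x)=\int\frac s2e^{-s|x|}\,d\nu(s)=\frac1{\sqrt{2\pi|x|}}+O(1).
\end{equation}
Thus $K$ is positive, even and decreasing in $|x|$, and $\int K=1$. Moreover $|K'(x)|\lesssim|x|^{-3/2}$, and all derivatives of $K$ are $O(e^{-\pi|x|/2})$ for $|x|\ge1$.

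By a \emph{solitary wave} we mean a nonzero even solution $\vp\in H^\infty(\R)$ of \eqref{eq:profile} with $c>1$ and $\max\vp<c/2$. It is positive, since $\vp=(c-\M)^{-1}\vp^2$. It decays exponentially \cite{BEP}, and so do its derivatives. Set
\[
p=c-2\vp>0,\qquad \mL=p-\M .
\]
The operator $\mL$ is bounded and self-adjoint, its essential spectrum lies in $(0,\infty)$, and
\[
\mL\vp'=0,\qquad \mL\vp=-\vp^2,\qquad \mL1=c-1-2\vp .
\]
The following conditions are those verified in \cite{SW} for small waves and in \cite{Cadiot} for $c=1.1$.

\begin{assumption}\label{ass:1}
\emph{(S1)} $\mL$ has exactly one negative eigenvalue, counted with multiplicity. \emph{(S2)} $\ker\mL$ is spanned by $\vp'$. \emph{(S3)} $\ip{\vp}{\mL^{-1}\vp}<0$.
\end{assumption}

Under (S2), apply the implicit function theorem to even functions with $\cosh(ax)\vp\in H^k$, where $a>0$ is small. It embeds $\vp$ in a real-analytic curve $c\mapsto\vp_c$ of solitary waves, with $\mL\partial_c\vp_c=-\vp_c$. Hence (S3) says that $P'(c)>0$, where $P(c)=\|\vp_c\|^2$.

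\begin{lemma}\label{lem:basic}
Under \emph{(S1)}, $\vp'<0$ on $(0,\infty)$. Under Assumption \ref{ass:1}, $\ip{\mL w}w\ge0$ for $w\perp\vp$, with equality only for multiples of $\vp'$.
\end{lemma}
\begin{proof}
Since $\ip{\mL\vp}\vp<0$, (S1) gives $\mL\ge0$ on odd functions. On these functions $\M$ acts on $(0,\infty)$ with the positive kernel $K(x-y)-K(x+y)$. By the Perron--Frobenius argument, the null vector $\vp'$ has a strict sign there and spans the odd kernel. For the second claim, note that $\ip{\mL\partial_c\vp}{\partial_c\vp}<0$, and that $\vp^\perp$ is the $\mL$-orthogonal complement of $\partial_c\vp$.
\end{proof}

Convergence requires one more condition, which we verify in Section \ref{sec:spectral}.

\begin{assumption}\label{ass:2}
The operator $\partial_x\mL$ on $L^2(\R)$ has no eigenvalue in $i\R\setminus\{0\}$.
\end{assumption}

\subsection{Dissipative solutions}

For smooth $u$ we have $2u\,\M u_x=\partial_xJ(u)$, where
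\begin{equation}\label{eq:J}
J(u)(x)=2\iint_{y<x<z}|K'(z-y)|\,u(y)u(z)\,dy\,dz,\qquad |J(u)|\le K*u^2 .
\end{equation}
The bound follows from $2|u(y)u(z)|\le u(y)^2+u(z)^2$. Thus $J(u)$ is defined for all $u\in L^2$.

\begin{definition}
A \emph{dissipative solution} with datum $u_0\in L^2$ is a bounded, weakly continuous map $u:[0,\infty)\to L^2$ with the following properties. First, $u(0)=u_0$ and $u\in L^4((0,t)\times\R)$ for all $t$. Second, $u$ solves \eqref{eq:WE} in distributions. Third, for some Radon measure $\mu\ge0$ on $[0,\infty)\times\R$,
\begin{equation}\label{eq:energy}
\partial_t(u^2)+\partial_x\left(\tfrac43u^3+J(u)\right)=-\mu,\qquad u^2|_{t=0}=u_0^2 .
\end{equation}
\end{definition}

This is the entropy condition for the single entropy $u^2$. Global smooth solutions satisfy it with $\mu=0$. Identities obtained by testing \eqref{eq:energy} on $[t_1,t_2]$ hold for $t_1=0$ or almost every $t_1$, and almost every $t_2$. In particular $\|u(t)\|^2+\mu([0,t]\times\R)=\|u_0\|^2$ for almost every $t$, so $\|u(t)\|\le\|u_0\|$ for every $t$.

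\begin{prop}\label{prop:exist}
Every $u_0\in L^2(\R)$ is the datum of a dissipative solution.
\end{prop}

The proof is in the Appendix. Uniqueness is neither claimed nor needed. Both the existence and the stability proofs use the following form of the interaction identity of \cite{Golse,GP}. Let $\theta$ be the product of $1_{(0,\infty)}$ with a function in $C_c^\infty(-1,1)$ that equals $1$ near $0$. Then $\theta'=\delta_0+\theta_1$ with $\theta_1\in C_c^\infty$.

\begin{lemma}\label{lem:divcurl}
Suppose that $A_t+B_x=G$ and $D_t+E_x=F$ on $(t_1,t_2)\times\R$. Assume that $A\in L^4$ is weakly continuous in $L^2_x$, that $B,G\in L^2$, $D\in L^2\cap L^\infty_tL^1_x$ and $E\in L^1\cap L^{4/3}$, and that $F$ is a finite measure. Let $\Psi=\theta*A$. For every bounded Lipschitz function $\varrho(t,x)$,
\begin{equation}\label{eq:divcurl}
\iint\varrho(AE-BD)=\Big[\int\varrho\Psi D\Big]_{t_1}^{t_2}-\iint\Big\{\Psi(\varrho_tD+\varrho_xE+\varrho F)+\varrho(\theta_1*A)E+\varrho(\theta*G-\theta_1*B)D\Big\}.
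\end{equation}
\end{lemma}
\begin{proof}
The function $\Psi$ is bounded and continuous. It satisfies $\Psi_x=A+\theta_1*A\in L^4$ and $\Psi_t=\theta*G-B-\theta_1*B\in L^2$. Test the second equation with mollifications of $\varrho\Psi$ and pass to the limit.
\end{proof}

\subsection{The branch of solitary waves}

We need to know that Assumption \ref{ass:1} persists until $P'$ vanishes. The next lemma adapts the Hamiltonian identity of \cite{CS,FLS} to the kernel \eqref{eq:kernel}.

\begin{lemma}\label{lem:half}
Let $\vp$ be a solitary wave with $\vp'<0$ on $(0,\infty)$. Let $Y$ be real and even, with $Y-Y_\infty\in H^\infty$ for a constant $Y_\infty$. If $\mL Y$ is constant and $Y(0)=0$, then $Y=0$.
\end{lemma}
\begin{proof}
The constant is $(c-1)Y_\infty$. Put $Y_s=(1-s^{-2}\partial_x^2)^{-1}Y$, so that $\M Y=\int Y_s\,d\nu(s)$. Integration by parts and $Y=Y_s-s^{-2}Y_s''$ give $2\int_0^\infty Y_sY'=Y_\infty^2+Y_s(0)^2$. Multiply $pY-\M Y=(c-1)Y_\infty$ by $2Y'$ and integrate over $(0,\infty)$. The result is
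\[
(c-1)Y_\infty^2+\int_0^\infty p'Y^2\,dx+\int Y_s(0)^2\,d\nu(s)=0 .
\]
Since $p'>0$ on $(0,\infty)$, we get $Y=0$.
\end{proof}

Let $Q(x)=\frac32\sech^2(x/2)$ be the KdV soliton.

\begin{prop}\label{prop:branch}
There are $c_*\in(1,2]$ and a real-analytic curve of solitary waves $\vp_c$, defined for $c$ in $(1,c_*]$ and slightly beyond, with the following properties. Assumption \ref{ass:1} holds for $1<c<c_*$, and $P'(c_*)=0$. Moreover $\vp_c(x)=(c-1)Q_c(\sqrt{6(c-1)}\,x)$, where $\cosh(x/2)(Q_c-Q)\to0$ in $H^2$ as $c\to1$.
\end{prop}
\begin{proof}
\emph{Small waves} (compare \cite{SW}). The equation for $Q_c$ is $Q_c=G_cQ_c^2$, where $G_c$ has symbol $(c-1)/(c-m(\sqrt{6(c-1)}\,\xi))$. As $c\to1$, this symbol tends to $(1+\xi^2)^{-1}$ uniformly on $|\im\xi|\le\frac12$. Since $Q$ is nondegenerate among even functions, the implicit function theorem gives $Q_c$.

The operators $2G_c^{1/2}Q_cG_c^{1/2}$ converge in norm to a compact operator whose largest eigenvalues are $2,1,\frac35$, all simple. They also have the eigenvalue $1$, because $\mL\vp_c'=0$. This proves (S1) and (S2) for $c$ near $1$. Up to a positive factor, the quantity in (S3) is $\ip{(1-2G_cQ_c)^{-1}G_cQ_c}{Q_c}$, which tends to $-\frac92$.

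\emph{Continuation.} Let $(1,c_*)$ be the largest interval to which the curve extends with Assumption \ref{ass:1} satisfied. Integrating \eqref{eq:profile} gives $\int\vp_c^2=(c-1)\int\vp_c$. Hence $c-1\le\vp_c(0)<c/2$ and $c_*\le2$. The identity
\begin{equation}\label{eq:sqrt}
(c/2-\vp_c)^2=c^2/4-K*\vp_c
\end{equation}
shows that the waves are equicontinuous. Along a sequence $c\uparrow c_*$ they converge locally uniformly to an even solution $\vp_*$. This solution is nonincreasing on $(0,\infty)$ and satisfies $c_*-1\le\vp_*(0)\le c_*/2$. The corresponding operator $\mL_*$ is not negative definite on any two-dimensional space.

The limit of $\vp_*$ at infinity is $0$ or $c_*-1$. In the second case $\mL_*\le2-c_*-\M$, which is negative on an infinite-dimensional space. So the limit is $0$.

Suppose that $\vp_*(0)=c_*/2$. By \cite{EMV}, such an even monotone solution satisfies $c_*/2-\vp_*(x)\sim\sqrt{\pi/8}\,|x|^{1/2}$ as $x\to0$. For $w_\ell=\ell^{-3/4}1_{[-\ell,\ell]}$ we then have, as $\ell\to0$,
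\[
\ip{\mL_*w_\ell}{w_\ell}\to\frac43\sqrt{\frac\pi2}-\frac{2^{3/2}\cdot8}{3\sqrt{2\pi}}<-1 .
\]
Also $\ip{\mL_*w_\ell}{w_{\ell'}}=O((\ell'/\ell)^{1/4})$ for $\ell'\le\ell$. This produces two negative directions, a contradiction. Hence $\vp_*(0)<c_*/2$.

By monotonicity the waves of the sequence are uniformly small outside a fixed interval. The formula $\vp_c=(c-\M)^{-1}\vp_c^2$ then gives uniform exponential decay, and \eqref{eq:sqrt} gives convergence in every $H^k$. So $\vp_*$ is a solitary wave that satisfies (S1), and $\mL_*\ge0$ on $\vp_*^\perp$.

\emph{Nondegeneracy at $c_*$.} The odd kernel is spanned by $\vp_*'$, as in Lemma \ref{lem:basic}. Suppose that $w\ne0$ is an even element of $\ker\mL_*$. Then $w\perp\vp_*$, since otherwise some $\vp_*-\alpha w$ would be a negative direction in $\vp_*^\perp$. Thus $\mL_*z=\vp_*$ has an even solution $z\in H^\infty$. By Lemma \ref{lem:half}, $w(0)\neq0$, so we may add a multiple of $w$ to $z$ to get $z(0)=-\frac12$. Then $Y=1+2z$ satisfies $\mL_*Y=c_*-1$ and $Y(0)=0$, which contradicts Lemma \ref{lem:half}.

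Hence (S2) holds, and the curve extends analytically through $(\vp_*,c_*)$. The maximality of $c_*$ forces $P'(c_*)=0$.
\end{proof}

\section{Spectral stability}\label{sec:spectral}

Let $H^k_a$ be the space with norm $\|e^{ax}w\|_{H^k}$, and let $L^2_a=H^0_a$. We study the linearized operator $\mA=\partial_x\mL$ on $L^2_a$, with domain $H^1_a$.

\subsection{Decay in weighted spaces}

\begin{lemma}\label{lem:spectrum}
Let $\vp_c$ be an analytic curve of solitary waves, with $c$ in a compact interval. For every small $a>0$ there is $b>0$ such that the following hold.

\emph{(i)} $\mA$ generates a $C_0$-semigroup on $L^2_a$. Its spectrum in $\re\lambda\ge-b$ consists of finitely many eigenvalues of finite multiplicity. In this half-plane the resolvent is bounded for large $|\lambda|$, uniformly in $c$.

\emph{(ii)} $\mA$ has the same eigenvalues in $i\R\setminus\{0\}$ on $L^2_a$ and on $L^2$. The eigenfunctions are smooth and decay exponentially.

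\emph{(iii)} Under Assumption \ref{ass:1}, no eigenvalue has positive real part, and the generalized kernel is spanned by $\vp'$ and $\partial_c\vp$.
\end{lemma}
\begin{proof}
Let $\varpi(\xi)=\xi(c-m(\xi))$. On $\R$ we have $\varpi'\ge c-1$. Choose $a$ so small that $\vp=O(e^{-3a|x|})$, and that $\re\varpi'\ge\frac{c-1}2$ and $c-m\neq0$ on the strip $|\im\xi|\le a$. Then $\varpi$ is injective on the strip, and $\im\varpi\ge\frac{c-1}2\im\xi$ on its upper half.

(i) We have
\[
\frac cp(\lambda-\mA)=\big(\lambda-i\varpi(-i\partial_x)\big)+\Big(\frac cp-1\Big)(\lambda+\M\partial_x)-\frac{cp'}p .
\]
The first term is invertible from $H^1_a$ to $L^2_a$ for $\re\lambda>-a(c-1)/2$, and the other two are compact. So $\lambda-\mA$ is Fredholm of index zero there.

Next we pair $(\lambda-\mA)w$ with $pw$ in $L^2_a$. The transport term contributes $a\|pw\|_{L^2_a}^2$ to the real part. The operator $e^{ax}\M\partial_xe^{-ax}$ is skew-adjoint up to order $-\frac12$, and its commutator with $p$ has order $-\frac12$. For $\re\lambda\ge-\frac a2\min p$ this gives
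\[
\re\ip{(\lambda-\mA)w}{pw}_{L^2_a}\ge\frac a2\|pw\|_{L^2_a}^2-C\|w\|^2_{H^{-1/4}_a}.
\]
The Lumer--Phillips theorem now provides the semigroup. Moreover
\[
|\lambda|\,\|w\|_{H^{-1}_a}\lesssim\|w\|_{L^2_a}+\|(\lambda-\mA)w\|_{L^2_a}.
\]
By interpolation, $\|w\|_{L^2_a}\lesssim\|(\lambda-\mA)w\|_{L^2_a}$ for large $|\lambda|$. The analytic Fredholm theorem completes (i).

(ii) Let $\mA w=i\tau w$ with $\tau\in\R\setminus\{0\}$, and put $h=2\vp w$. Then $\hat h$ is analytic in the strip, and
\begin{equation}\label{eq:what}
\hat w=\frac{\xi\hat h}{\varpi-\tau}.
\end{equation}
This holds on $\R$ if $w\in L^2$, and on $\R+ia$ if $w\in L^2_a$. The denominator has a single zero $\xi_\tau$, which is simple, real and nonzero. If $w\in L^2$, then necessarily $\hat h(\xi_\tau)=0$. If $w\in L^2_a$, we write the real number $\int\bar hw$ by Plancherel's formula and move the contour down to $\R$. Its imaginary part is $-\xi_\tau|\hat h(\xi_\tau)|^2/(2\varpi'(\xi_\tau))$, so again $\hat h(\xi_\tau)=0$. In both cases \eqref{eq:what} is analytic in the strip, and $w\in L^2_a\cap L^2_{-a}$. Smoothness follows from $p>0$.

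(iii) If $\mA w=\lambda w$ with $\re\lambda>0$, the denominator $\varpi+i\lambda$ has no zero in $0\le\im\xi\le a$, so $w\in H^1$. Pairing the equation with $\vp$ and with $\mL w$ gives $w\perp\vp$ and $\ip{\mL w}w=0$. By Lemma \ref{lem:basic}, $w=0$.

If $\mA w=0$, then $\mL w=0$, so $w=2(c-\M)^{-1}(\vp w)\in L^2$ is a multiple of $\vp'$. We have $\mA\partial_c\vp=-\vp'$. The chain stops there, because the range of $\mA$ is orthogonal to $\vp$ while $\ip{\partial_c\vp}\vp>0$.
\end{proof}

Let $\mQ$ be the spectral projection that removes the generalized kernel.

\begin{prop}\label{prop:linear}
Under Assumptions \ref{ass:1} and \ref{ass:2}, and for small $a>0$, every solution $w\in C([0,t];H^{-2}_a)$ of $w_t=\mA w+f$ satisfies
\[
\int_0^t\|\mQ w\|_{H^{-2}_a}^2\lesssim\|w(0)\|_{H^{-2}_a}^2+\int_0^t\|\mQ f\|_{H^{-2}_a}^2 ,
\]
with a constant independent of $t$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:spectrum}, the resolvent on the range of $\mQ$ is uniformly bounded in $\re\lambda\ge0$. The Gearhart--Pr\"uss theorem \cite{Pruss} shows that $e^{t\mA}\mQ$ decays exponentially on $L^2_a$. By ellipticity, $(1-\mA)^2$ is an isomorphism from $L^2_a$ to $H^{-2}_a$, so the same decay holds on $H^{-2}_a$. We conclude by Duhamel's formula.
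\end{proof}

\subsection{A criterion excluding embedded eigenvalues}

Let $\mD$ be the Fourier multiplier with symbol $-\xi m'(\xi)$. This symbol is comparable to $\xi^2(1+|\xi|)^{-5/2}$. Hence $\|f\|_*=\|\mD^{-1/2}f\|$ is finite for odd Schwartz functions.

\begin{prop}\label{prop:criterion}
Let $\vp$ satisfy Assumption \ref{ass:1}. If
\begin{equation}\label{eq:criterion}
4\,\min_{\alpha\in\R}\|\vp\vp'-\alpha\vp'\|_*\ \min_{\alpha\in\R}\|x\vp-\alpha\vp'\|_*<\|\vp\|^2,
\end{equation}
then $\vp$ satisfies Assumption \ref{ass:2}. Inequality \eqref{eq:criterion} holds for $\vp_c$ when $c$ is close to $1$.
\end{prop}
\begin{proof}
Let $\mA w=\lambda w$ with $\lambda\in i\R\setminus\{0\}$. By Lemma \ref{lem:spectrum}, $w$ is smooth and decays exponentially. The function $\mL w$ is orthogonal to $\vp'$ and solves $\lambda\mL w=\mL(\mL w)'$. Write $\mL w=\psi+\gamma\vp$ with $\psi\perp\vp$. Then
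\[
\psi\perp\vp',\qquad \mL\psi'=\lambda\psi+\lambda\gamma\vp .
\]
Pairing with $\vp$ gives $\lambda\gamma\|\vp\|^2=2\ip\psi{\vp\vp'}$. Pairing with $x\psi$ and taking real parts gives
\[
\ip{\mL\psi}\psi+\ip{\mD\psi}\psi+\int xp'|\psi|^2=-\frac4{\|\vp\|^2}\re\Big(\ip\psi{\vp\vp'}\,\overline{\ip\psi{x\vp}}\Big).
\]
By Lemma \ref{lem:basic}, the first and third terms are nonnegative. On the right we may subtract multiples of $\vp'$ from $\vp\vp'$ and from $x\vp$. The Cauchy--Schwarz inequality and \eqref{eq:criterion} then force $\psi=0$. Hence $\gamma=0$ and $\lambda w=\mA w=0$.

Now let $c\to1$. In the variables of Proposition \ref{prop:branch}, $\mD/(c-1)$ tends to $-2\partial_x^2$. Put $Z(x)=\int_x^\infty yQ(y)\,dy$. The ratio of the two sides of \eqref{eq:criterion} tends to
\[
\frac13\,\min_\alpha\|\tfrac12Q^2-\alpha Q\|\ \min_\alpha\|Z-\alpha Q\| .
\]
We have $\int Q^2=6$, $\int Q^3=\frac{36}5$ and $\int Q^4=\frac{324}{35}$, so the first minimum squared is $\frac{27}{175}$. Also $\ip ZQ=18$, and
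\[
\|Z\|^2\le Z(0)\int Z=6\ln2\cdot2\pi^2<83 .
\]
So the second minimum squared is less than $83-54=29$. The limit squared is therefore less than $\frac{27\cdot29}{9\cdot175}<\frac12$.
\end{proof}

\subsection{Finiteness of the exceptional set}

\begin{theorem}\label{th:finite}
The set $\mathcal X$ of speeds $c\in(1,c_*)$ for which $\vp_c$ violates Assumption \ref{ass:2} is finite.
\end{theorem}
\begin{proof}
Fix $c_0\in(1,c_*]$. Take a contour, symmetric about the real axis, that encloses exactly the purely imaginary eigenvalues of $\mA_{c_0}$ on $L^2_a$, including zero. By Lemma \ref{lem:spectrum}(i), it encloses all purely imaginary eigenvalues of $\mA_c$ for $c$ near $c_0$.

The family $\mA_c$ is analytic, with a fixed domain. Its restriction to the enclosed spectral subspace has a characteristic polynomial
\[
\lambda^2\prod_k(\lambda-\lambda_k(c))
\]
with real coefficients that are analytic in $c$ \cite{Kato}. The factor $\lambda^2$ comes from $\vp_c'$ and $\partial_c\vp_c$. Therefore
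\[
\Delta(c)=\prod_{k,l}\big(\lambda_k(c)+\lambda_l(c)\big)
\]
is analytic near $c_0$.

For $c<c_*$, Lemma \ref{lem:spectrum}(iii) gives $\lambda_k\neq0$ and $\re\lambda_k\le0$. Since the $\lambda_k$ are invariant under conjugation, $\Delta(c)=0$ exactly when one of them is purely imaginary. By Lemma \ref{lem:spectrum}(ii), this means that $c\in\mathcal X$.

So if $\mathcal X$ accumulates at $c_0$, it contains all $c<c_*$ near $c_0$. The set of accumulation points is thus open and closed in $(1,c_*]$. By Proposition \ref{prop:criterion}, $\mathcal X$ misses an interval $(1,1+\varepsilon)$. Hence $\mathcal X$ has no accumulation point in $[1,c_*]$.
\end{proof}

\section{Computation of the bounds}\label{sec:bounds}

Fix $n\ge1$ solitary waves that satisfy Assumptions \ref{ass:1} and \ref{ass:2}, with speeds $c_1^0<\dots<c_n^0$. For $c$ near $c_j^0$, let $\vp_c$ be the local curve through the $j$th wave. Fix $\beta\in(1,c_1^0)$ and put $\beta'=(1+\beta)/2$. We choose $a>0$ so small that the following hold.
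\begin{itemize}
\item Proposition \ref{prop:linear} applies to each wave.
\item $K$ at infinity, and $\vp_c$ with its derivatives in $x$ and $c$, are $O(e^{-12a|x|})$.
\item The kernel $\tilde K=e^{4a|x|}K$ satisfies $\int\tilde K<\beta'$.
\end{itemize}
Implicit constants depend only on the waves, on $\beta$ and on $a$.

Let $u$ be a dissipative solution. Given $y_1^0<\dots<y_n^0$, set
\begin{equation}\label{eq:delta}
\delta=\Big\|u_0-\sum_j\vp_{c_j^0}(\cdot-y_j^0)\Big\|+\sum_{j<n}e^{-a(y_{j+1}^0-y_j^0)} .
\end{equation}
Let $\sigma>0$ be a small parameter, and assume that $\delta\le\sigma^3$.

\subsection{Modulation}

We write
\[
u=U+v,\qquad U=\sum_j\vp_j,\qquad \vp_j=\vp_{c_j(t)}(x-y_j(t)),\qquad \ip v{\vp_j}=\ip v{\vp_j'}=0 ,
\]
and we set $g(t)=\sum_{j<n}e^{-a(y_{j+1}-y_j)}$. The Jacobian of the orthogonality conditions is invertible when $\|v\|$ and $g$ are small, because $P'(c_j^0)\neq0$. So the decomposition exists at $t=0$, with
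\[
\|v(0)\|+g(0)+\sum_j|c_j(0)-c_j^0|\lesssim\delta .
\]
Since $u$ is Lipschitz with values in $H^{-2}$, it continues with Lipschitz parameters while $\|v\|$ and $g$ stay small.

We work on an interval $[0,t_*]$ on which $|c_j-c_j^0|\le\sigma^2$ and $g\le\sigma$. By orthogonality, $\|u\|^2=\|v\|^2+\sum P(c_j)+O(g^2)$. Hence
\begin{equation}\label{eq:L2}
\|v(t)\|^2\lesssim\delta^2+g(t)^2+\sum_j|c_j(t)-c_j(0)|\lesssim\sigma^2 .
\end{equation}
The remainder satisfies
\begin{align}
v_t+\partial_x\left(v^2+2Uv+\M v\right)&=r,\label{eq:v}\\
\partial_t(v^2)+\partial_x\left(\tfrac43v^3+2Uv^2+J(v)\right)&=-2U_xv^2+2rv-\mu .\label{eq:v2}
\end{align}
Here $r=r_0+\sum_{j\ge1}r_j$, where
\[
r_j=(\dot y_j-c_j)\vp_j'-\dot c_j\,\partial_c\vp_j,\qquad r_0=-\partial_x\sum_{i\ne k}\vp_i\vp_k .
\]
Identity \eqref{eq:v2} follows from \eqref{eq:energy} and from \eqref{eq:WE} multiplied by the function $U$, which is smooth in $x$.

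We measure $v$ near the $j$th wave by
\[
e_j(t)=g^2+\int\zeta(x-y_j)v^2\,dx,\qquad \zeta(x)=\frac1{e^{-2ax}+e^{4ax}},\qquad \mathcal E_j=\int_0^{t_*}e_j\,dt .
\]
Differentiating the orthogonality conditions gives
\begin{equation}\label{eq:mod}
|\dot y_j-c_j|\lesssim e_j^{1/2},\qquad|\dot c_j|\lesssim e_j,\qquad |r|\lesssim\sum_ke_k^{1/2}e^{-8a|x-y_k|}.
\end{equation}
The bound for $\dot c_j$ is quadratic because $(2\vp_j+\M)\vp_j'=c_j\vp_j'$ is orthogonal to $v$. In particular $\dot y_j=c_j^0+O(\sigma)$. The waves therefore separate linearly, so $g\lesssim\delta$ and $\int_0^{t_*}g^2\lesssim\delta^2$.

Our goal is the bound $\mathcal E_j\lesssim\mathcal R_j$, where
\[
\mathcal R_j=\delta^2+\sum_{k>j}\mathcal E_k+\delta\sum_k\mathcal E_k .
\]

\subsection{The bound on the cubic terms}

Let $\varrho_0$ be either $\zeta$ or $\sech(4a\,\cdot)$, and let $X$ be Lipschitz with $|\dot X|\le1+c_n^0$. Set
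\[
\varrho(t,x)=\varrho_0(x-X(t)),\qquad\Phi(t,x)=\int_{-\infty}^x\varrho(t,z)\,dz .
\]
Then $|\varrho_x|\le4a\varrho$ and $\varrho\le4a\Phi$. On an interval $[t_1,t_2]\subset[0,t_*]$, define
\[
\mathcal D=\iint\varrho v^2,\qquad
\mathcal B=\int\Phi v^2\Big|_{t_1}+\int\Phi v^2\Big|_{t_2}+\iint\Phi\,d\mu,\qquad
\mathcal S=\sum_k\int\Phi(t,y_k)\,e_k\,dt .
\]
Since $\Phi(t,x)\le e^{4a|x-y_k|}\Phi(t,y_k)$ and $e^{-4a|x|}\le2\zeta$, \eqref{eq:mod} gives
\begin{equation}\label{eq:source}
\iint\Phi\left((U+|U_x|)v^2+|rv|\right)\lesssim\mathcal S .
\end{equation}

\begin{lemma}\label{lem:cubic}
We have $\iint\varrho|v|^3\le o(1)(\mathcal D+\mathcal B+\mathcal S)$, where $o(1)\to0$ as $\sigma\to0$, uniformly in $X$, $t_1$ and $t_2$.
\end{lemma}
\begin{proof}
Write $\mathcal C=\iint\varrho|v|^3$ and $\mathcal T=\mathcal D+\mathcal B+\mathcal S$. Apply Lemma \ref{lem:divcurl} to \eqref{eq:v} and \eqref{eq:v2}. The terms containing $U$ cancel in $AE-BD$, which equals
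\[
\tfrac13v^4+vJ(v)-v^2\M v .
\]
By \eqref{eq:L2} and \eqref{eq:mod}, the functions $\Psi$, $\theta_1*A$, $\theta_1*B$ and $\theta*r$ are all $O(\sigma)$ in $L^\infty$. By \eqref{eq:J} and \eqref{eq:source}, the right side of \eqref{eq:divcurl} is therefore $O(\sigma)(\mathcal C+\mathcal T)$.

Next, \eqref{eq:J} gives
\[
\int\varrho\left(|vJ(v)|+v^2|\M v|\right)\le2\int\varrho\,v^2\,\tilde K*|v| .
\]
Given $\kappa>0$, split $\tilde K$ into a part supported in $[-1,1]$ with $L^1$ norm at most $\kappa$ and a part in $L^2$. After integration in time, the first part contributes $O(\kappa\,\mathcal C)$, and the second at most $C_\kappa\sigma\mathcal D$. Hence
\[
\iint\varrho v^4\lesssim(\kappa+\sigma)\,\mathcal C+C_\kappa\sigma\mathcal T .
\]
Since $\mathcal C^2\le\mathcal D\iint\varrho v^4$, we obtain $\mathcal C\lesssim(\kappa+C_\kappa\sigma^{1/2})\mathcal T$. Choose first $\kappa$ and then $\sigma$.
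\end{proof}

\subsection{The bound along supercritical paths}

\begin{lemma}\label{lem:mono}
Let $\varrho_0=\sech(4a\,\cdot)$ and $\dot X\ge\beta'$. For small $\sigma$,
\[
\int\Phi v^2\Big|_{t_2}+\mathcal D\lesssim\int\Phi v^2\Big|_{t_1}+\mathcal S .
\]
\end{lemma}
\begin{proof}
Test \eqref{eq:v2} with $\Phi$. By \eqref{eq:J}, $\int\varrho|J(v)|\le\int\tilde K\cdot\int\varrho v^2$. Together with \eqref{eq:source}, this gives
\[
\Big[\int\Phi v^2\Big]_{t_1}^{t_2}+\iint\Phi\,d\mu+\Big(\beta'-\int\tilde K\Big)\mathcal D\le\frac43\iint\varrho|v|^3+C\mathcal S .
\]
By Lemma \ref{lem:cubic}, the cubic term is absorbed by the other terms.
\end{proof}

Take $X=y_j+R$ with $R\ge1$. Then $\Phi(t,y_j)\lesssim e^{-4aR}$, and $\Phi(t,y_k)\lesssim\delta$ for $k<j$. Hence, uniformly in $R$,
\begin{equation}\label{eq:right}
\int_0^{t_*}\!\!\int\sech\big(4a(x-y_j-R)\big)\,v^2\lesssim e^{-4aR}\mathcal E_j+\mathcal R_j .
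\end{equation}

\subsection{The bound on high frequencies}

In this subsection and the next we fix $j$ and move the origin to $y_j(t)$. We write $c=c_j^0$, $\vp=\vp_{c_j^0}$ and $p=c-2\vp$, and we set
\[
\mathcal Z_j=\int_0^{t_*}\|\zeta^{1/2}v\|_{H^{-2}}^2\,dt .
\]

\begin{lemma}\label{lem:high}
For small $\sigma$, $\mathcal E_j\lesssim\mathcal Z_j+\mathcal R_j$.
\end{lemma}
\begin{proof}
Take $\varrho_0=\zeta$ and $X=y_j$, and test \eqref{eq:v2} with $W=p\Phi$. This weight is comparable to $\Phi$, and all its derivatives are $O(\zeta)$. We get
\[
\Big[\int Wv^2\Big]_0^{t_*}+\iint W\,d\mu=\iint\Big\{\big(W'(2U-\dot y_j)-2WU_x\big)v^2+W'J(v)+\tfrac43W'v^3+2Wrv\Big\}.
\]
If $U$ and $\dot y_j$ are replaced by $\vp$ and $c$, the coefficient of $v^2$ becomes
\[
-pW'+p'W=-p^2\zeta .
\]
It is bounded above by a negative multiple of $\zeta$, because $\max\vp<c/2$. The replacement costs $O(\sigma\mathcal E_j+\mathcal R_j)$, by the argument for \eqref{eq:source}. The terms $r_k$ with $k\neq j$ contribute $O(\mathcal R_j)$ in the same way.

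The function $Wr_j\zeta^{-1/2}$ has $H^2$ norm $O(e_j^{1/2})$, so $r_j$ contributes $O(\mathcal E_j^{1/2}\mathcal Z_j^{1/2})$. By Lemma \ref{lem:cubic}, the cubic term is $o(1)(\mathcal E_j+\mathcal B+\mathcal R_j)$.

It remains to estimate
\[
\int W'J(v)=2\iint_{y<z}|K'(z-y)|\big(W(z)-W(y)\big)v(y)v(z)\,dy\,dz .
\]
Split $K'$ smoothly at distance $\kappa$ from the origin. The inner part contributes $O(\kappa^{1/2})\int\zeta v^2$. The outer part is a quadratic form in $\zeta^{1/2}v$. Its kernel is smooth, and all derivatives of the kernel decay exponentially in $|z-y|$. By Schur's test it is at most $C_\kappa\|\zeta^{1/2}v\|^2_{H^{-2}}$. We conclude by taking $\kappa$ and then $\sigma$ small.
\end{proof}

\subsection{The bound on low frequencies}

\begin{lemma}\label{lem:low}
For every $R\ge1$ there is $C_R$ such that
\[
\mathcal Z_j\lesssim\left(e^{-2aR}+C_R\sigma^2\right)\mathcal E_j+C_R\mathcal R_j ,
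\]
where the implicit constant is independent of $R$.
\end{lemma}
\begin{proof}
Let $\chi$ be a translate of a fixed smooth cutoff, equal to $1$ for $x\le R$ and to $0$ for $x\ge R+1$. By \eqref{eq:v}, the function $w=\chi v$ solves $w_t=\mA w+f$, where
\[
f=[\chi,\mA]v+\chi\,\partial_x\big((\dot y_j-c)v-2(U-\vp)v-v^2\big)+\chi r .
\]
Write $b(t)=\int\sech(4a(x-R))v^2\,dx$. We estimate the terms of $\mQ f$ in $H^{-2}_a$.

The commutator is the sum of $-\chi'pv$ and an integral operator with kernel $-K'(x-y)(\chi(x)-\chi(y))$. This kernel is integrable near the diagonal and decays exponentially away from $(R,R)$. So the commutator has norm $O(e^{aR}b^{1/2})$.

On the support of $\chi$ we have $e^{ax}\le C_R\zeta^{1/2}$. Since $L^1\subset H^{-1}$, the terms containing $v^2$, $\dot y_j-c$ and $\vp_j-\vp$ have norm at most $C_R\sigma e_j^{1/2}$.

The terms containing $\vp_k$ or $r_k$ with $k\ne j$ have norm at most $C_R\,g\sum_ke_k^{1/2}$.

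Finally, $\mQ$ annihilates $\vp'$ and $\partial_c\vp$. Hence $\mQ(\chi r_j)$ has norm $O((\sigma+e^{-aR})e_j^{1/2})$.

Since $\|w(0)\|_{H^{-2}_a}\le C_R\delta$, Proposition \ref{prop:linear} and \eqref{eq:right} give
\[
\int_0^{t_*}\|\mQ w\|^2_{H^{-2}_a}\lesssim\left(e^{-2aR}+C_R\sigma^2\right)\mathcal E_j+C_R\mathcal R_j .
\]
The orthogonality conditions imply $|\ip w\vp|+|\ip w{\vp'}|\lesssim(\sigma+e^{-aR})e_j^{1/2}$. These two functionals are independent on the generalized kernel, because $P'(c)\neq0$. So the same bound holds with $w$ in place of $\mQ w$. Lastly,
\[
\|\zeta^{1/2}v\|_{H^{-2}}\lesssim\|w\|_{H^{-2}_a}+b^{1/2},
\]
and we use \eqref{eq:right} once more.
\end{proof}

\subsection{Proof of asymptotic stability}

\begin{theorem}\label{th:nonlinear}
Let $\vp_{c_1^0},\dots,\vp_{c_n^0}$ satisfy Assumptions \ref{ass:1} and \ref{ass:2}, and let $1<\beta<c_1^0<\dots<c_n^0$. There are $a,\delta_*,C>0$ with the following property. Suppose that the quantity $\delta$ in \eqref{eq:delta} is at most $\delta_*$, and let $u$ be any dissipative solution with datum $u_0$. Then there are Lipschitz functions $y_j$ and speeds $c_j^+$, with $|c_j^+-c_j^0|\le C\delta$ and $y_j(t)/t\to c_j^+$, such that
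\begin{gather}
\sup_{t\ge0}\Big\|u(t)-\sum_j\vp_{c_j^0}(\cdot-y_j(t))\Big\|\le C\delta,\label{eq:orb}\\
\lim_{t\to\infty}\Big\|u(t)-\sum_j\vp_{c_j^+}(\cdot-y_j(t))\Big\|_{L^2(x>\beta t)}=0 .\label{eq:asy}
\end{gather}
The total dissipation satisfies $\mu([0,\infty)\times\R)\le C\delta^2$.
\end{theorem}
\begin{proof}
In Lemmas \ref{lem:high} and \ref{lem:low}, choose $R$ large and then $\sigma$ small. This gives $\mathcal E_j\lesssim\mathcal R_j$. Descending induction from $j=n$ yields
\[
\sum_j\mathcal E_j\lesssim\delta^2+\delta\sum_j\mathcal E_j .
\]
Hence $\sum_j\mathcal E_j\lesssim\delta^2$, uniformly in $t_*$. By \eqref{eq:mod} and \eqref{eq:L2},
\[
|c_j(t)-c_j(0)|\lesssim\delta^2,\qquad |c_j(t)-c_j^0|+g(t)+\|v(t)\|\lesssim\delta\le\sigma^3 .
\]
These bounds improve the conditions that define $[0,t_*]$, so the decomposition holds for all time. This proves \eqref{eq:orb}. The bound on $\mu$ follows from $\|u\|^2=\|v\|^2+\sum P(c_j)+O(g^2)$. Since $\dot c_j$ is integrable, $c_j(t)$ has a limit $c_j^+$. Since $\int_0^\infty e_j<\infty$, \eqref{eq:mod} gives $y_j(t)/t\to c_j^+$.

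To prove \eqref{eq:asy}, fix a large $t_1$ and apply Lemma \ref{lem:mono} with $X(t)=X_1+\beta'(t-t_1)$. Take $X_1$ so large that $\int\Phi v^2\le1/t_1$ at time $t_1$. For large $t$, $\Phi$ is bounded below on $x>\beta t$, because $\beta'<\beta$. Hence
\[
\limsup_{t\to\infty}\int_{x>\beta t}v^2\lesssim\frac1{t_1}+\sum_k\int_{t_1}^\infty e_k\,dt .
\]
Weak lower semicontinuity extends the estimate from almost every $t$ to every $t$. Letting $t_1\to\infty$ proves \eqref{eq:asy}.
\end{proof}

Combining Theorem \ref{th:nonlinear} with Propositions \ref{prop:exist} and \ref{prop:branch} and Theorem \ref{th:finite} gives our main result.

\begin{theorem}[Asymptotic stability of solitary waves in the Whitham equation]\label{th:main}
Let $\vp_c$ be the branch of solitary waves issuing from the KdV limit, and let $c_*$ be the first critical point of its momentum. There is a finite set $\mathcal X\subset(1,c_*)$ with the following property. Let $n\ge1$, let $c_1^0<\dots<c_n^0$ belong to $(1,c_*)\setminus\mathcal X$, and let $1<\beta<c_1^0$. Then every $u_0\in L^2(\R)$ for which \eqref{eq:delta} is small enough has a global dissipative solution, and every such solution satisfies \eqref{eq:orb} and \eqref{eq:asy}.
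\end{theorem}

\section{Conclusion}

For the WE, the spectral conditions of \cite{Cadiot} and the absence of embedded eigenvalues imply nonlinear asymptotic stability in $L^2$, even though nearby solutions may break. These hypotheses hold along the branch up to the first critical point of the momentum, with at most finitely many exceptions.

Whether exceptions occur remains open. For a given wave, the scalar inequality \eqref{eq:criterion} is enough to rule this out. It involves only integrals of the profile, so it could be checked with the enclosures of \cite{Cadiot}; we have not carried out that computation. We also have not treated positive surface tension, or the fate of solutions near the waves beyond $c_*$.

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
Let $u=u^\varepsilon$ be the global smooth solution of
\[
u_t+\partial_x(\M u+u^2)=\varepsilon u_{xx},
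\]
with mollified data that converge to $u_0$ in $L^2$. The quantities $\sup_t\|u\|$ and $\varepsilon\iint u_x^2$ are bounded uniformly in $\varepsilon$. We have $A_t+B_x=0$ and $D_t+E_x=F$ with
\[
A=u,\quad B=u^2+\M u-\varepsilon u_x,\quad D=u^2,\quad E=\tfrac43u^3+J(u)-2\varepsilon uu_x,\quad F=-2\varepsilon u_x^2 .
\]
Fix a bounded time interval and apply Lemma \ref{lem:divcurl} with $\varrho=1$. The term $\varepsilon u^2u_x$ integrates to zero, and we obtain
\[
\iint u^4\lesssim1+\iint|u|^3\lesssim1+\Big(\iint u^4\Big)^{1/2}.
\]
So $u$ is bounded in $L^4$.

For compactness we follow \cite{Golse}. Apply the lemma to the differences $d_hA,\dots,d_hF$, where $d_hf=f(\cdot+h)-f$ and $0<h<1$. The leading term is
\[
\tfrac43\,d_hu\;d_h(u^3)-\big(d_h(u^2)\big)^2=\tfrac13(d_hu)^4 .
\]
The right side of \eqref{eq:divcurl} is $O(h^{1/2})$, since $d_h$ can be moved onto $\theta$ and $\theta_1$. The viscous terms on the left are $O(\varepsilon^{1/2})$. For the nonlocal terms, $\|d_h\M u\|\lesssim h^{1/2}$, and \eqref{eq:J} gives
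\[
\|d_hJ(u)\|_{L^1_x}\lesssim\|u\|^2\int_0^\infty|K'(z)|\min(z,h)\,dz\lesssim h^{1/2}.
\]
As $J(u)$ is bounded in $L^2_{t,x}$, interpolation gives $\|d_hJ(u)\|_{L^{4/3}}\lesssim h^{1/4}$. Therefore
\[
\iint(d_hu)^4\lesssim h^{1/4}+\varepsilon^{1/2}.
\]
Since $u_t$ is bounded in $L^\infty_tH^{-2}$, a subsequence with $\varepsilon\to0$ converges in $L^4_{\rm loc}$, and weakly in $L^2$ at each time. A further subsequence of $2\varepsilon u_x^2$ converges weakly to a measure $\mu\ge0$. The decay of $K$ allows us to pass to the limit in $\M u$ and $J(u)$. This gives \eqref{eq:WE} and \eqref{eq:energy}.
\end{proof}

\end{document}
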